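\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{Non-realizability of the pure braid group as homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen proved that for $n\ge 9$ the pure braid group $PB_n$ does not lift to the area-preserving homeomorphisms of the disk. We remove the area hypothesis and find the exact range: $PB_n$ lifts to the homeomorphism group if and only if $n\le 3$. For $n\ge 4$, no finite-index subgroup of the braid group lifts. The same proof shows that the mapping class group of a closed genus $g$ surface with $n$ marked points has a finite-index subgroup that lifts if and only if $3g-3+n\le 1$.
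\end{abstract}

\maketitle

\section{Introduction}
Let $D^2_n$ be a closed disk with $n$ marked interior points. Write $\Homeo_+(D^2_n)$ for the group of its homeomorphisms that are the identity on the boundary and permute the marked points. Passing to isotopy classes gives a surjection
\[
p_n:\Homeo_+(D^2_n)\to B_n
\]
onto the braid group. A \emph{realization} of a subgroup $\Gamma<B_n$ is a section of $p_n$ over $\Gamma$. The whole group $B_n$ has no realization by $C^1$ diffeomorphisms for $n\ge5$, by Salter--Tshishiku \cite{ST}, and none by homeomorphisms for $n\ge 6$, by Chen \cite{Chen19}. Their arguments rest on Thurston stability and on torsion, and they do not reach the pure braid group $PB_n$. This left the following problem; see \cite{ST,MT} and \cite[Problem 1.1]{Chen20}.

\begin{qu}
For which $n$ can $PB_n$ be realized by homeomorphisms, or by diffeomorphisms?
\end{qu}

The best earlier result known to us is the theorem of Chen \cite{Chen20} that there is no realization by \emph{area-preserving} homeomorphisms when $n\ge 9$. We give a complete answer. Below, the twist about the boundary of the disk counts as a Dehn twist.

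\begin{thm}\label{main}
If $n\ge 4$, then no subgroup of $B_n$ that contains a nonzero power of every Dehn twist has a realization by homeomorphisms. In particular this holds for $PB_n$ and for every finite-index subgroup of $B_n$. If $n\le 3$, then $PB_n$ has a realization by smooth area-preserving diffeomorphisms.
\end{thm}

We deduce this from a theorem about all surfaces without boundary. Let $S_{g,n}$ be the closed oriented surface of genus $g$ with $n$ marked points.

\begin{thm}\label{surfaces}
If $3g-3+n\ge 2$, then $\Homeo_+(S_{g,n})\to\Mod(S_{g,n})$ has no section over any subgroup that contains a nonzero power of every Dehn twist. In particular it has no section over any finite-index subgroup.
\end{thm}

This range is also exact. For $3g-3+n\le1$ the group $\Mod(S_{g,n})$ has a free (possibly trivial) subgroup of finite index, and free subgroups always lift.

For closed surfaces of genus $g\ge2$, Theorem \ref{surfaces} answers a question of Farb \cite[Question 6.6]{Farb} and settles the ``robust non-lifting'' problem of Mann--Tshishiku \cite{MT}. Morita \cite{Mor} had treated finite-index subgroups for $C^2$ diffeomorphisms in large genus. For homeomorphisms, the full mapping class group was treated by Markovic \cite{Mar} and Markovic--\v{S}ari\'c \cite{MS}, with later proofs in \cite{LC,Chen19,CS}. Our theorem does not cover the Torelli group, for which Chen--Markovic \cite{CM} have an area-preserving result.

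\para{Comparison with earlier methods}
The proofs in \cite{CM,Chen20} study one annulus. They use area to produce an irrational rotation number there, and then contradict a relation among Dehn twists. We use neither rotation numbers nor such a relation. We attach a continuum in the universal cover to each side of each lifted curve, and show that the way these continua must meet is impossible in a disk.

Some ingredients are borrowed. The idea of localizing a realized twist by means of a commuting Anosov or pseudo-Anosov class is due to Markovic \cite{Mar}; see also \cite{FH,LC,CM}. Our version, Lemma \ref{nodrift}, uses the limiting procedure behind the shadowing theorems of Handel \cite{Han} and Fathi \cite{Fat}. Lemma \ref{chain} is a two-ended analogue of the interpolation between arcs used by Honda--Kazez--Mati\'c \cite{HKM}. The final contradiction is in the spirit of van Kampen's obstruction to embedding $K_{3,3}$ in the plane.

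\para{Organization of the paper}
\begin{itemize}
\item Section 2 contains three lemmas of plane topology.
\item Section 3 reduces both theorems to a statement about the sphere with five cone points, and constructs the continua.
\item Section 4 outlines and then completes the proof.
\end{itemize}

\section{Continua in the disk}
Let $\D\subset\mathbb C$ be the closed unit disk and $S^1$ its boundary. Intervals in $S^1$ run counterclockwise. A \emph{continuum} is a nonempty compact connected set.

\subsection{The angle function of a pair of continua}

\begin{defn}[Framed pair]
A \emph{framed pair} consists of disjoint continua $F,F'\subset\D$, each meeting $S^1$ in a closed interval, together with lifts $J,J'\subset\R$ of these intervals such that $J'<J<J'+2\pi$.
\end{defn}

\begin{lem}\label{angle}
For a framed pair there is a unique continuous branch $\Theta:F\times F'\to\R$ of $\arg(u-v)$ such that $\Theta(e^{i\alpha},e^{i\beta})=(\alpha+\beta+\pi)/2$ for $\alpha\in J$ and $\beta\in J'$.
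\end{lem}
\begin{proof}
Choose disjoint connected open neighborhoods $U,U'$ of $F,F'$ in $\D$. Both meet $S^1$. So each point of one of them can be joined to infinity in $\mathbb C$ without meeting the other, and a loop in one has winding number zero about every point of the other. Hence $\arg(u-v)$ has a continuous branch on $U\times U'$. The stated formula is a branch on $J\times J'$, because $e^{i\alpha}-e^{i\beta}=2i\sin\frac{\alpha-\beta}{2}\,e^{i(\alpha+\beta)/2}$. Uniqueness holds since $F\times F'$ is connected.
\end{proof}

We call $\Theta$ the \emph{angle function}. Shrinking the continua and their lifted intervals restricts $\Theta$. Adding $2\pi$ to both lifts adds $2\pi$ to $\Theta$.

\begin{lem}\label{periodic}
Let $(F_1,F_1')$ and $(F_2,F_2')$ be framed pairs with angle functions $\Theta_1$ and $\Theta_2$. Let $t$ be an orientation-preserving homeomorphism of $\D$ that maps each of the four continua onto itself. Then for $u\in F_1\cap F_2$ and $v\in F_1'\cap F_2'$, the sequence
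\[
r\longmapsto(\Theta_2-\Theta_1)(t^ru,v),\qquad r\in\Z,
\]
is periodic.
\end{lem}
\begin{proof}
The map $t$ fixes the endpoints of the four intervals. Let $\tilde t$ be the lift of $t|_{S^1}$ to $\R$ that has fixed points; it preserves the four lifted intervals. Consider the circle-valued function $\arg(tu-tv)-\arg(u-v)$ on the space of ordered pairs of distinct points of $\D$. On pairs $(e^{i\alpha},e^{i\beta})$ it has the real lift $(\tilde t\alpha-\alpha+\tilde t\beta-\beta)/2$. These pairs form a connected subspace that carries the fundamental group, so the lift extends to a continuous real function $\delta$ on the whole space. By connectedness,
\[
\Theta_j(tu,tv)=\Theta_j(u,v)+\delta(u,v)\quad\text{on }F_j\times F_j'.
\]

Put $K=F_1\cap F_2$, $K'=F_1'\cap F_2'$ and $\nu=\Theta_2-\Theta_1$. Then $\nu:K\times K'\to2\pi\Z$ is continuous and $\nu(tu,tv)=\nu(u,v)$. Call $u,u'\in K$ equivalent if $\nu(u,\cdot)=\nu(u',\cdot)$ on $K'$. By uniform continuity the classes are open in $K$, so there are finitely many. The map $t$ permutes them, and so a power of $t$ preserves each one.
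\end{proof}

\subsection{Three pairs of closed sets}
The next lemma is a variant of Sperner's lemma.

\begin{lem}\label{cover}
Let $p_1,q_3,p_2,q_1,p_3,q_2$ be distinct points of $S^1$ in counterclockwise order. For $i=1,2,3$ let $Z_i,Z_i^*$ be closed sets with
\[
Z_i\cup Z_i^*=\D,\qquad Z_i\cap S^1=[q_i,p_i],\qquad Z_i^*\cap S^1=[p_i,q_i].
\]
Then at least one of $Z_1\cap Z_2\cap Z_3$ and $Z_1^*\cap Z_2^*\cap Z_3^*$ is nonempty.
\end{lem}
\begin{proof}
We may assume that the six points are equally spaced. The midpoints $e^{i\alpha_j}$ of the intervals $[q_j,p_j]$ are then equally spaced too. Put $f_j=\dist(\cdot,Z_j^*)-\dist(\cdot,Z_j)$. At $e^{i\alpha}$ this function has the sign of $\cos(\alpha-\alpha_j)$. So the restriction of $(f_1,f_2,f_3)$ to $S^1$ is linearly homotopic, in the complement of the diagonal line of $\R^3$, to a round circle about that line. Hence $f_1(x)=f_2(x)=f_3(x)$ for some $x\in\D$. If this value is $\ge0$, then $x$ lies in every $Z_j$. Otherwise it lies in every $Z_j^*$.
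\end{proof}

\section{Half-planes and characteristic continua}

\subsection{The sphere with five cone points}
Let $O=X/\Pi$ be a hyperbolic orbifold whose underlying surface is a sphere, with a set $P$ of five cone points of order $2$. Here $X$ is the interior of $\D$ with the Poincar\'e metric. An orientation-preserving homeomorphism of $(S^2,P)$ lifts to $X$. Each lift is a quasi-isometry and extends to $\D$, and lifted isotopies do not change the boundary values. The lifts, up to lifted isotopy, form a group $\M$ that acts on $S^1$ and fits into
\[
1\to\Pi\to\M\to\Mod(S_{0,5})\to1.
\]

An \emph{arc} is an embedded geodesic segment of $O$ that joins two distinct cone points and contains no others. An embedded path of this kind is isotopic to a unique arc, and disjoint paths give disjoint arcs. A component of the preimage of an arc is a complete geodesic of $X$, which we call a \emph{line}. Distinct lines have no common endpoint.

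A \emph{half-plane} $h$ is the closure in $\D$ of one side of a line $\partial h$. The opposite half-plane is $h^*$, and $h\cap S^1$ is the \emph{interval} of $h$. An element $f\in\M$ acts on lines and half-planes through their endpoints, and we write $f_*$ for this action.

For distinct arcs $a,b$, let $\iota(a,b)$ be the number of points of $a\cap b$, where common endpoints count once and other points count twice. Put $\iota(a,a)=0$. We use the same notation for lines over $a$ and $b$.

The lines over an arc $a$ cut $X$ into closed convex \emph{regions}. Cutting $O$ along $a$ gives a disk $M_a$ with three cone points, which is double covered by a one-holed torus. So the interior of a region $R$ can be identified with the universal cover of $\R^2\setminus\Z^2$. The boundary lines of $R$ become the lifted punctures, and the cone points lie over $\frac12\Z^2\setminus\Z^2$. We call this the \emph{flat model} of $R$. Geodesic and straight representatives are both in minimal position, so crossing and separation can be read off in the model.

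A \emph{lattice line} is a straight line through at least two points of $\Z^2$. A \emph{midline} is a straight line halfway between two adjacent parallel lattice lines. Two slopes are \emph{Farey neighbors} if their primitive vectors form a basis of $\Z^2$. The classification of curves and arcs on the one-holed torus gives the following.

\begin{fact}\label{flat}
Let $R$ be a region of $a$.
\begin{enumerate}
\item The arcs disjoint from $a$ correspond to the rational slopes. The lines in the interior of $R$ are the lifts of midlines.
\item Let $\iota(a,b)>0$. The lines over $b$ meet $R$ in lifts of primitive lattice segments, possibly with parallel copies. These have one, two or three slopes, which are pairwise Farey neighbors. Apart from thin rectangles between parallel copies, they cut $R$ into lifts of lattice strips, parallelograms or triangles respectively, with no punctures in their interiors.
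\item In (2), the segments project to $\iota(a,b)$ disjoint segments of the torus. If $e$ is the arc disjoint from $a$ with the slope of one of them, then $\iota(e,b)$ is the number of those with other slopes. Thus $\iota(e,b)<\iota(a,b)$.
\item Given a puncture of $R$ and a rational direction there, some line meets $R$ in the primitive segment that leaves the puncture in this direction. If the slope is that of an arc $e$ as in (1), the line can be taken over an arc disjoint from $e$. For a sequence of directions in which consecutive slopes are Farey neighbors, we can also arrange that consecutive lines lie over disjoint arcs.
\end{enumerate}
\end{fact}

Here is the construction for (4). Half of the primitive segment projects to an embedded path in $M_a$ from the boundary to a cone point, and this path misses $e$. Two points of $\partial M_a$ map to the endpoints of $a$. Slide the end of the path to one of them, and reglue to get an arc. Farey neighbors give disjoint paths. However the first has been completed, the second can be slid to the other of the two points while staying disjoint from it.

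Let $T_a$ be the Dehn twist about the boundary of a regular neighborhood of $a$. For a half-plane $h$ with $\partial h$ over $a$, let $R(h)\subset h$ be the region of $a$ adjacent to $\partial h$. Let $z_h\in\M$ be the lift of $T_a$ that fixes the limit set of $R(h)$ pointwise. On $S^1$ it is an earthquake along the lines over $a$. With a suitable choice of handedness, it has these standard properties.

\begin{fact}\label{twist}
\begin{enumerate}
\item $fz_hf^{-1}=z_{f_*h}$ for $f\in\M$.
\item $z_h$ preserves every half-plane whose boundary line lies in $R(h)$. In each open interval complementary to the limit set of $R(h)$, it moves every point strictly counterclockwise.
\item $z_{h^*}=\gamma z_h$, where $\gamma\in\Pi$ is a nontrivial translation along $\partial h$ that commutes with $z_h$.
\end{enumerate}
\end{fact}

\subsection{Lifting through branched covers}
Both main theorems follow from the next one, which is proved in Section 4.

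\begin{thm}\label{disk}
Let $G<\M$ contain a finite-index subgroup $\Pi_0$ of $\Pi$ and a positive power of every $z_h$. Then there is no action of $G$ on $\D$ by homeomorphisms that extends its action on $S^1$ and in which $\Pi_0$ acts by deck transformations.
\end{thm}

\begin{proof}[Proof of Theorem \ref{surfaces}, assuming Theorem \ref{disk}]
We first find a finite orbifold cover $\pi:O'\to O$ of genus $g$ with at most $n$ cone points and with $|\pi^{-1}(P)|\ge n$. By Riemann--Hurwitz, a cover of degree $d$ and genus $g$ has $d-4g+4$ cone points and has $3d-2g+2$ points over $P$. So we need
\begin{equation}\label{range}
d-4g+4\le n\le 3d-2g+2 .
\end{equation}
Iterated double covers, each branched at two cone points, give genus $0$ covers whose degree is any power of two. A further double cover, branched at $2g+2$ cone points, gives a genus $g$ cover for every power of two $d\ge\max(2,4g-4)$. For $g\ge2$, unbranched covers of the genus $2$ cover of degree $4$ also give $d=4g-4$.

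The ranges \eqref{range} for $d$ and $2d$ leave no integer between them. The first range is $[5,5]$ for $g=0$ and $[2,6]$ for $g=1$. For $g\ge2$ the degree $4g-4$ gives $[0,10g-10]$, and the first admissible power of two gives a range that starts below $4g-4$. So the cover exists whenever $3g-3+n\ge2$.

Choose a set $N\subset\pi^{-1}(P)$ of $n$ points containing all cone points of $O'$, and identify $(O',N)$ with $S_{g,n}$. Write $O'=X/\Pi_0$. Let $G_1<\M$ consist of the elements that normalize $\Pi_0$ and fix each point of $\pi^{-1}(P)$. This subgroup has finite index, and it has a natural homomorphism to $\Mod(S_{g,n})$ that is trivial on $\Pi_0$.

Suppose that $\Gamma<\Mod(S_{g,n})$ contains a nonzero power of every Dehn twist and has a section $\mathcal E$. Let $G<G_1$ be the preimage of $\Gamma$. A sufficiently divisible power of $z_h$ lies in $G_1$ and maps to a product of powers of twists about disjoint curves. So a further power lies in $G$. For $f\in G$ with image $\bar f\in\Gamma$, the homeomorphism $\mathcal E(\bar f)$ has a unique lift to $X$ with the same boundary values as $f$. These lifts define an action of $G$ on $\D$ of the kind excluded by Theorem \ref{disk}.
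\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{surfaces}]
Let $n\ge4$, and suppose that $\Gamma<B_n$ contains a nonzero power of every Dehn twist and has a realization. Embed $PB_4$ in $PB_n$ using a subdisk with four marked points. Restrict the realization to $\Gamma\cap PB_4$ and forget the other marked points. This realizes $\Gamma\cap PB_4$ on $D^2_4$.

Collapsing the boundary to a fifth marked point maps $PB_4$ onto the pure mapping class group of $S_{0,5}$. The kernel is generated by the central boundary twist $T_\partial$. Let $H<PB_4$ be the kernel of the linking number of the first two strands. Since $T_\partial$ has linking number $1$, the group $H$ maps isomorphically to the pure mapping class group. Each Dehn twist of $S_{0,5}$ is the image of an element $T$ or $TT_\partial^{-1}$ of $H$, where $T$ is a Dehn twist. So the image of $\Gamma\cap H$ contains a nonzero power of every Dehn twist and has a realization on $S_{0,5}$. This contradicts Theorem \ref{surfaces}.

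For $n\le2$ the group $PB_n$ is trivial or generated by $T_\partial$. The group $PB_3$ is the product of $\langle T_\partial\rangle$ and a free group on two Dehn twists. Represent all these generators by smooth area-preserving twists, with $T_\partial$ supported in a boundary collar disjoint from the other supports. This gives a realization.
\end{proof}

\subsection{Chains of half-planes}
Call half-planes $h\subsetneq h'$ \emph{adjacent} if their arcs are equal or disjoint, and no line over either arc separates $\partial h$ from $\partial h'$. In this case $\partial h\subset R(h')$.

\begin{lem}\label{chain}
Any half-planes $h\subsetneq h'$ are joined by a chain $h=h_0\subsetneq h_1\subsetneq\dots\subsetneq h_k=h'$ in which consecutive terms are adjacent.
\end{lem}
\begin{proof}
Let $\ell=\partial h$ and $\ell'=\partial h'$ lie over arcs $a$ and $b$. The statement is symmetric in $\ell$ and $\ell'$, by passing to opposite half-planes. We induct first on $\iota(a,b)$, and then on the finite number of lines over $a$ or $b$ that separate $\ell$ from $\ell'$. If there is such a line, we insert it and apply induction to both halves. So assume there is none. If $\iota(a,b)=0$ we are done, so assume also that $\iota(a,b)>0$.

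Let $R=R(h^*)$. No boundary line of $R$ separates $\ell$ from $\ell'$, so $\ell'$ crosses $R$ in a segment $\tau$. Cut $R$ along the lines over $b$, and let $\Delta$ be the piece adjacent to $\tau$ on the side of $\ell$. Then $\ell$ meets $\Delta$, since otherwise the line through another side of $\Delta$ would separate $\ell$ from $\ell'$. As $\ell$ misses $\tau$, the piece $\Delta$ is not a thin rectangle. So in the flat model $\Delta$ is a triangle, a parallelogram or a strip. It has $\tau$ as an edge, and $\ell$ is a vertex that is not an endpoint of $\tau$.

Let $\tilde e$ be the midline parallel to $\tau$ that passes through $\Delta$, and let $e$ be its arc. We have $\iota(a,e)=0$ and $\iota(e,b)<\iota(a,b)$. If $\tilde e$ separates $\ell$ from $\ell'$, then induction finishes the proof. This always happens when $\Delta$ is a triangle or a parallelogram.

In the remaining case $\Delta$ is a strip, $e$ is disjoint from both $a$ and $b$, and $\ell,\ell'$ both bound the same half $\Delta^+$ of $\Delta\setminus\tilde e$. Now pass to the flat model of the region $R'$ of $e$ that contains $\Delta^+$. Here $\tilde e$ is a puncture $o$, and directions at $o$ are measured by an angle in $\R$. For a rational direction $\theta$, let $L(\theta)$ be the lifted midline of direction $\theta$ nearest to $o$ that is seen from $o$ in the directions $(\theta,\theta+\pi)$. The lines over $a$ and $b$ are midlines of two different slopes, and $\Delta^+$ is the lift of the punctured parallelogram that they cut out around $o$. So $\ell=L(\theta)$ and $\ell'=L(\theta')$, say with $\theta<\theta'$. If $\theta'<\theta+\pi$, these lines would cross at a corner of the parallelogram. Hence $\theta'>\theta+\pi$.

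Choose rational directions
\[
\theta+\pi=\varphi_0<\varphi_1<\dots<\varphi_s=\theta'
\]
such that consecutive ones differ by less than $\pi$ and are Farey neighbors. Fact \ref{flat}(4) gives lines $m_0,\dots,m_s$ that cross $\tilde e$ and enter $R'$ in these directions, such that consecutive terms of
\[
\ell,\ m_0,\ \dots,\ m_s,\ \ell'
\]
lie over disjoint arcs. The lines $m_j$ cross $\tilde e$ in order. The line $\ell$ lies in the sector $(\theta,\varphi_0)$, and $\ell'$ lies in the sector $(\varphi_s,\varphi_s+\pi)$. So each $m_j$ separates its predecessor from its successor. The case $\iota=0$, applied to consecutive terms, completes the proof.
\end{proof}

\subsection{Characteristic continua}
For the rest of the paper, suppose for a contradiction that $G$ acts on $\D$ as in Theorem \ref{disk}. We write $fx$ for this action and keep $f_*$ for the action on lines and half-planes.

Each $f\in G$ is a quasi-isometry of $X$. Indeed, let $f_0$ be a lift of a homeomorphism of $O$ that represents $f$. The function $d(fx,f_0x)$ is invariant under the cocompact group $\Pi_0\cap f^{-1}\Pi_0f$, so it is bounded.

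Given a half-plane $h$, choose $m>0$ with $z_h^m\in G$ and define
\[
Q(h)=\{x\in\D:\ \text{the closure of }\{z_h^{mj}x\}_{j\in\Z}\text{ contains neither endpoint of }\partial h\}.
\]
This does not depend on $m$, because $z_h$ fixes both endpoints. Hence $fQ(h)=Q(f_*h)$ for $f\in G$. Moreover
\begin{equation}\label{disjoint}
Q(h)\cap Q(h^*)=\emptyset .
\end{equation}
To see this, take $\gamma$ as in Fact \ref{twist}(3), and take $m$ such that also $\gamma^m\in\Pi_0$. If $x\in Q(h)$, then $z_{h^*}^{mj}x=\gamma^{mj}z_h^{mj}x$ converges to the attracting endpoint of $\gamma$ as $j\to+\infty$.

\begin{lem}\label{nodrift}
The set $Q(h)$ contains a neighborhood in $\D$ of the open interval of $h$.
\end{lem}
\begin{proof}
Write $\ell=\partial h$ and $R=R(h)$, let $a$ be the arc under $\ell$, and let $z=z_h^m\in G$. Choose half-planes $h_1,h_2$ bounded by midlines of $R$ with different slopes. The twists $z_{h_1},z_{h_2}$ preserve $R$. For a suitable $m'>0$, the element $\phi_0=z_{h_1}^{m'}z_{h_2}^{-m'}$ lies in $G$ and acts on the torus by a hyperbolic matrix. So it is pseudo-Anosov on $M_a$.

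Lift its two invariant measured geodesic laminations to $R$. We use their standard structure; see \cite{CB}. They have no isolated leaves, and no leaf of one shares an endpoint with a leaf of the other. For each lamination, the complementary component adjacent to $\ell$ is bounded by $\ell$ and a periodic bi-infinite chain of leaves, with consecutive leaves asymptotic. Each leaf of the chain cuts off from $\ell$ a closed half-disk $k\subset h$. As $k$ ranges over these half-disks for both laminations, their open intervals cover the open interval of $h$. So it suffices to treat a point $\xi$ in the open interval of one such $k$.

Let $\mu$ be the transverse measure of the corresponding lamination. Up to the stabilizer of $R$ in $\Pi_0$, there are only finitely many half-disks of this kind along all the boundary lines of $R$. So $\phi_0^{-i}\delta\phi_0^{j}$ preserves $k$ for some $i\ne j$ and some $\delta$ in that stabilizer. Taking this element or its inverse, we obtain $\phi\in G$ that preserves $k$ and the lamination and multiplies $\mu$-widths by some $\lambda>1$. It preserves $h$, so it commutes with $z$. The element $z$ fixes the endpoints of every leaf.

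For $x\in X$, let $u_0(x)$ be the $\mu$-measure of the set of leaves in $k$ that separate $x$ from $\ell$. If $f$ is $\phi$ or $z$, and $x$ is farther than some constant from a leaf $L$, then $fx$ lies on the corresponding side of $f_*L$, because $f$ is a quasi-isometry. The leaves that meet a ball of fixed radius have uniformly bounded measure. Hence the functions
\[
u_0\circ\phi-\lambda u_0\qquad\text{and}\qquad u_0\circ z-u_0
\]
are bounded on $X$. Therefore $u=\lim_{j\to\infty}\lambda^{-j}u_0\circ\phi^j$ exists and satisfies $|u-u_0|\le C$ for some $C$. Since $z$ commutes with $\phi$, we also have $u\circ z=u$. In particular, if $u_0(x)>2C$, then $u_0$ is positive on the whole $z$-orbit of $x$, and this orbit lies in $k$.

The boundary leaf of $k$ is not isolated, so a set of leaves of positive measure separates $\xi$ from $\ell$. For large $j$, the images of these leaves under $\phi^j_*$ have measure greater than $2C$. So $\xi$ has a neighborhood $V\subset k$ such that $u_0(\phi^jx)>2C$ for all $x\in V\cap X$. The $z$-orbit of each $x\in V$ then lies in the compact set $\phi^{-j}(k)$; for $x\in S^1$ this is immediate. That set meets $S^1$ in the interval of $k$, so it contains neither endpoint of $\ell$. Thus $V\subset Q(h)$.
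\end{proof}

Let $U(h)$ be the component of the interior of $Q(h)$ that contains the open interval of $h$. By \eqref{disjoint}, the set $U(h^*)$ misses the open interval of $h$, and by definition it misses the endpoints.

\begin{defn}[Characteristic continuum]
Let $Z(h)$ be the component of $\D\setminus U(h^*)$ that contains the interval of $h$.
\end{defn}

\begin{prop}\label{walls}
The continua $Z(h)$ have the following properties.
\begin{enumerate}
\item $Z(h)\cap S^1=h\cap S^1$, and $fZ(h)=Z(f_*h)$ for $f\in G$.
\item $Z(h)\cup Z(h^*)=\D$.
\item If $h\subset h'$, then $Z(h)\subset Z(h')$.
\item If $h\subsetneq h'\subsetneq h''$, then $Z(h)\cap Z((h'')^*)=\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows from the construction.

For (2), every component $V$ of the open set $\D\setminus Z(h)$ meets $U(h^*)$. Otherwise $Z(h)\cup V$ would be a larger connected subset of $\D\setminus U(h^*)$. Hence $\D\setminus Z(h)$ is connected. It misses $U(h)$, because $U(h)\subset Z(h)$ by \eqref{disjoint}, and it contains the open interval of $h^*$. So it lies in $Z(h^*)$.

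For (3) and (4), we show that
\begin{equation}\label{mono}
h\subsetneq h'\quad\Longrightarrow\quad Z(h)\subset Z(h')\cap Q(h').
\end{equation}
By Lemma \ref{chain} we may assume that $h$ and $h'$ are adjacent. Then $z_{h'}$ preserves $h$, so a power of it preserves $Z(h)$. This compact set contains neither endpoint of $\partial h'$, and therefore $Z(h)\subset Q(h')$. By \eqref{disjoint}, the continuum $Z(h)$ misses $U((h')^*)$. It meets the interval of $h'$, so it lies in $Z(h')$. This proves \eqref{mono}, and (3) follows.

In (4), two applications of \eqref{mono} give $Z(h)\subset Q(h')$ and $Z((h'')^*)\subset Q((h')^*)$. These sets are disjoint by \eqref{disjoint}.
\end{proof}

\section{The proof of Theorem \ref{disk}}

\subsection{Outline of the proof}
Suppose that a point $y$ lies in three characteristic continua whose intervals cover $S^1$. We think of $y$ as the center of a tripod with three feet on the circle, as in the action of the mapping class group on triples of points at infinity \cite{Gro}. When the intervals are suitably placed, a Dehn twist turns this tripod into a second one whose feet interlace with those of the first. Two such tripods in a disk must cross, and the angle functions record three possible kinds of crossing. Each kind can be undone by iterating another twist, and Lemma \ref{periodic} then shows that it was absent from the start. So no such point $y$ exists. This is Proposition \ref{empty}.

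We then exhibit three lines for which Lemma \ref{cover} produces such a point.

\subsection{Triangles}
A \emph{triangle} of an arc $c$ is a lift of a lattice triangle of area $1/2$ in the flat model of a region $R$ of $c$. Its vertices are boundary lines $C_1,C_2,C_3$ of $R$. They cut off from $R$ open intervals $I_1,I_2,I_3$, which we label in counterclockwise order, with indices modulo $3$. Let $B_i$ be the midline through the triangle parallel to the side $C_iC_{i+1}$. It separates $C_{i+2}$ from $C_i$ and $C_{i+1}$.

\begin{prop}\label{empty}
Fix a triangle, and let $D_1,D_2,D_3$ be half-planes such that for each $i$:
\begin{enumerate}
\item[(a)] the interval of $D_i$ runs from a point of $I_i$ to a point of $I_{i+1}$;
\item[(b)] the intervals of $D_i$ and $D_{i+1}$ overlap;
\item[(c)] $\iota(\partial D_i,B_i)>0$.
\end{enumerate}
Then $Z(D_1)\cap Z(D_2)\cap Z(D_3)=\emptyset$.
\end{prop}

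\begin{proof}
Suppose that $y$ lies in all three continua.

\para{Step 1: invariant half-planes}
Let $h_i$ be the side of $B_i$ that contains $C_i$ and $C_{i+1}$, and put $R_i=R(h_i)$ and $t_i=z_{h_i}$. The next midline parallel to $B_i$ on this side lies beyond the lattice line through $C_i$ and $C_{i+1}$. So both of these lines lie in $R_i$, and $t_i$ preserves $I_i$ and $I_{i+1}$.

By (a), the line $\partial D_i$ crosses $C_i$ and $C_{i+1}$. By (c), it meets $R_i$ in a compact segment $\tau$. In the flat model of $R_i$, the lines $C_i$ and $C_{i+1}$ are midlines that cross $\tau$. Let $\Sigma$ be the open lattice strip parallel and adjacent to $\tau$ on the side outside $D_i$. It contains no punctures, so it lifts to $R_i$, and both $C_i$ and $C_{i+1}$ cross the lift.

Take a rational slope very close to that of $\tau$, but different from it. Its midlines are very closely spaced. Those that pass near the middle of $\Sigma$ alongside $\tau$ stay in $\Sigma$ for a long distance, so they miss $\tau$ and cross $C_i$ and $C_{i+1}$ outside $D_i$. Three of them bound half-planes
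\[
D_i\subsetneq A_i\subsetneq A_i^\circ\subsetneq E_i .
\]
Their intervals run from $I_i$ to $I_{i+1}$, and $t_i$ preserves all three. By Proposition \ref{walls},
\begin{equation}\label{thick}
y\in Z(A_i),\qquad Z(A_i)\cap Z(E_i^*)=\emptyset .
\end{equation}

\para{Step 2: a second point}
Let $z\in G$ be a large negative power of the lift of $T_c$ that fixes the limit set of $R$. It moves the points of each $I_i$ clockwise. It preserves $h_i$, so it commutes with $t_i$. Put
\[
y'=zy,\qquad A_i'=z_*A_i,\qquad E_i'=z_*E_i .
\]
Then $t_i$ preserves $A_i'$ and $E_i'$, and \eqref{thick} holds for the primed objects. If the power is large enough, the interval of $E_{i-1}'$ ends in $I_i$ before the interval of $E_i$ begins. Hence
\begin{equation}\label{interlace}
E_i\cap E_{i-1}'=\emptyset\qquad\text{for all }i.
\end{equation}

Lift the intervals $I_i$ to consecutive intervals $I_i\subset\R$, $i\in\Z$, with $I_{i+3}=I_i+2\pi$. Lift the intervals of $A_i,E_i,A_i',E_i'$ so that they run from $I_i$ to $I_{i+1}$. By \eqref{thick} and \eqref{interlace}, $(Z(A_i),Z(A_{i-1}'))$ is a framed pair. Let $\theta_i$ be the value of its angle function at $(y,y')$. Then
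\begin{equation}\label{shift}
\theta_{i+3}=\theta_i+2\pi .
\end{equation}

\para{Step 3: consecutive angles are equal}
We prove that $\theta_1=\theta_2$. The same argument gives $\theta_i=\theta_{i+1}$ for every $i$, which contradicts \eqref{shift}.

Let $t\in G$ be a negative power of $t_1$. Consider the framed pairs
\[
\big(Z(A_1),\,Z(E_1^*)\big)\qquad\text{and}\qquad\big(Z((E_1')^*),\,Z(A_1')\big).
\]
Here the interval of $E_1^*$ is lifted to run from $I_{-1}$ to $I_1$, and that of $(E_1')^*$ is lifted to run from $I_2$ to $I_4$. Let $\Theta_1$ and $\Theta_2$ be the angle functions. By \eqref{interlace} we have $A_0'\subset E_1^*$ and $A_2\subset (E_1')^*$. So both functions are defined at $(y,y')$, with values $\theta_1$ and $\theta_2$. The map $t$ preserves all four continua. By Lemma \ref{periodic}, the sequence
\[
\nu_r=(\Theta_2-\Theta_1)(t^ry,y')
\]
is periodic. As $\nu_0=\theta_2-\theta_1$, it suffices to show that $\nu_r=0$ for all large $r$.

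Let $W$ be the open interval that $B_1$ cuts off from $R_1$. It contains the closure of $I_3$ and is disjoint from $I_1$ and $I_2$. Under iteration of $t$, the points of $W$ converge to its initial endpoint, while $I_2$ is preserved. So for large $r$, the interval of $t^r_*E_2$ starts in $I_2$ and ends before $I_3$. It is therefore disjoint from the interval of $A_0'$.

Put $V=t^r_*A_2$, with its interval lifted to start in $I_2$. By \eqref{thick} and Proposition \ref{walls}, $Z(V)$ is disjoint from $Z(A_0')$. Since $t$ preserves $(E_1')^*$, we have $V\subset(E_1')^*$, so $Z(V)$ is also disjoint from $Z(A_1')$. By (b), the intervals of $A_1$ and $V$ overlap in $I_2$, and those of $A_0'$ and $A_1'$ overlap in $I_1$. Thus
\[
\big(Z(A_1)\cup Z(V),\ Z(A_0')\big)\qquad\text{and}\qquad\big(Z(V),\ Z(A_0')\cup Z(A_1')\big)
\]
are framed pairs. Their angle functions agree with each other on $Z(V)\times Z(A_0')$. The first agrees with $\Theta_1$ on $Z(A_1)\times Z(A_0')$, and the second agrees with $\Theta_2$ on $Z(V)\times Z(A_1')$. Now
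\[
t^ry\in Z(A_1)\cap Z(V)\qquad\text{and}\qquad y'\in Z(A_0')\cap Z(A_1'),
\]
so the point $(t^ry,y')$ lies in all three products. Hence $\nu_r=0$.
\end{proof}

\subsection{Finishing the proof}
It remains to find a configuration in which Lemma \ref{cover} and Proposition \ref{empty} conflict.

\begin{lem}\label{star}
There are lines $\ell_1,\ell_2,\ell_3$, with $\ell_i$ joining $p_i$ to $q_i$, whose endpoints occur in the counterclockwise order $p_1,q_3,p_2,q_1,p_3,q_2$ and which have the following property. Let $H_i$ be the half-plane with interval $[q_i,p_i]$. Then each of the triples $(H_1,H_2,H_3)$ and $(H_1^*,H_2^*,H_3^*)$ satisfies the hypotheses of Proposition \ref{empty}, for a suitable triangle and after a cyclic relabeling.
\end{lem}
\begin{proof}
Fix a triangle of an arc $c$ in a region $R$, with vertices $C_i$ and intervals $I_i$. By Fact \ref{flat}(4), there is a line $\ell_i$ that meets $R$ in the primitive segment from $C_i$ through the midpoint of the opposite side. One endpoint $p_i$ lies in $I_i$. The segment ends at a puncture beyond the side $C_{i+1}C_{i+2}$, so the other endpoint $q_i$ lies in the gap between $I_{i+1}$ and $I_{i+2}$. This gives the stated order.

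Next we construct an arc $c'$ whose lines meet $R$ in segments of all three slopes of the triangle. The sides of the triangle project to three disjoint paths in $M_c$, each from the boundary to a cone point. Replace the third by a path that follows it, goes around its cone point, and returns to the boundary. There are now four ends on $\partial M_c$, in the cyclic order $1,2,3^-,3^+$. The orbifold $O$ is recovered by folding $\partial M_c$ onto $c$. Slide the ends so that the folding matches $2$ with $3^-$ and $3^+$ with $1$. The result is an embedded path between two distinct cone points; let $c'$ be its arc. All three pieces are essential in $M_c$, so straightening does not change their slopes.

The lines over $c$ and $c'$ therefore cut out a hexagon with sides on $C_1,C_1',C_2,C_2',C_3,C_3'$, in this order, where each $C_i'$ lies over $c'$. Apply Fact \ref{flat}(2) with the roles of the two arcs exchanged. It shows that $C_1',C_2',C_3'$ are the vertices of a triangle $\Delta'$ of $c'$. The interval $I_i'$ of this triangle runs from a point of $I_i$ to a point of $I_{i+1}$. Each of the three midlines of $\Delta'$ crosses two of the lines $C_i$.

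Let $w\in\M$ be the lift of $T_c$ that fixes the limit set of $R$. For every $k\in\Z$, the image $w^k_*\Delta'$ is a triangle of the arc $T_c^k(c')$, with intervals $w^kI_i'$. Each $w^kI_i'$ contains the gap between $I_i$ and $I_{i+1}$. Its endpoints tend to the terminal endpoints of $I_i$ and $I_{i+1}$ as $k\to+\infty$, and to their initial endpoints as $k\to-\infty$. Hence
\[
[q_{i+2},p_{i+1}]\subset w^kI_i'\quad\text{for }k\gg0,\qquad\qquad
[p_i,q_{i+2}]\subset w^kI_i'\quad\text{for }k\ll0 .
\]
The intervals on the left are the pairwise overlaps of $H_1,H_2,H_3$. Those on the right are the pairwise overlaps of $H_1^*,H_2^*,H_3^*$. So (a) and (b) hold for the first triple when $k\gg0$, and for the second when $k\ll0$.

For (c), let $b$ be the arc under a midline of $\Delta'$, and let $d$ be the arc under some $\ell_j$. Both have positive intersection with $c$. The standard twisting inequality \cite[Proposition 3.4]{FM} says that
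\[
i(T_\gamma^k\beta,\delta)\ge |k|\,i(\gamma,\beta)\,i(\gamma,\delta)-i(\beta,\delta)
\]
for simple closed curves $\beta,\gamma,\delta$. Applied to the curves surrounding $b$, $c$ and $d$, it gives $\iota(T_c^k(b),d)>0$ for all large $|k|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disk}]
Take $H_1,H_2,H_3$ from Lemma \ref{star}. By Proposition \ref{empty}, both
\[
Z(H_1)\cap Z(H_2)\cap Z(H_3)\qquad\text{and}\qquad Z(H_1^*)\cap Z(H_2^*)\cap Z(H_3^*)
\]
are empty. By Proposition \ref{walls}(1) and (2), the sets $Z(H_i)$ and $Z(H_i^*)$ satisfy the hypotheses of Lemma \ref{cover}, so one of these intersections is nonempty. This contradiction proves Theorem \ref{disk}, and with it Theorems \ref{main} and \ref{surfaces}.
\end{proof}

\end{document}
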